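\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\def\CC{\mathbb C}\def\RR{\mathbb R}\def\QQ{\mathbb Q}\def\ZZ{\mathbb Z}
\def\A{\mathcal A}\def\B{\mathcal B}\def\C{\mathcal C}\def\D{\mathcal D}\def\T{\mathcal T}
\def\U{\mathbf U}
\def\HH{\operatorname{HH}}\def\Hom{\operatorname{Hom}}\def\RHom{\operatorname{RHom}}
\def\Ext{\operatorname{Ext}}\def\Aut{\operatorname{Aut}}\def\fib{\operatorname{fib}}
\def\id{\operatorname{id}}

\title{Calabi--Yau categories with unbounded Hochschild homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
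\maketitle

\begin{abstract}
We construct connected smooth and proper Calabi--Yau dg categories of dimension four with
arbitrarily large Euler characteristic. The noncommutative form of the problem of bounding the
Hodge numbers of Calabi--Yau manifolds therefore has a negative answer in every dimension at least
four. The examples are obtained by gluing copies of the derived category of a rigid Calabi--Yau
threefold over closed hyperbolic surfaces. We also obtain an unbounded family of fractional
Calabi--Yau categories of fixed dimension which embed into derived categories of smooth projective
varieties.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$ with trivial canonical bundle. The
Hochschild--Kostant--Rosenberg isomorphism
\[
	\HH_i(D^b(X)) \cong \bigoplus_{p-q=i} H^q(X,\Omega^p_X)
\]
shows that the derived category of $X$ determines its total Betti number and its Euler
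characteristic. A problem going back to Yau asks whether these numbers are bounded in terms of $n$.
There are positive results for large classes of varieties, for example elliptically fibred ones
\cite{gross,fx}. Both the hypothesis and the conclusion make sense for dg categories:

\begin{defi}\label{defi:cy}
Let $\C$ be a smooth and proper dg category over $\CC$ with Serre bimodule $S$. We call $\C$
{\em Calabi--Yau of dimension $n$} if $S \simeq [n]$, and {\em connected} if $\HH^0(\C)=\CC$ and
$\HH^i(\C)=0$ for $i<0$. Its {\em Euler characteristic} is
\[
	\chi(\C) = \sum_i (-1)^i \dim \HH_i(\C).
\]
\end{defi}

By Kaledin's degeneration theorem \cite{kaledin}, the Hochschild class of an isomorphism
$S\simeq[n]$ lifts to negative cyclic homology. Such a category thus also carries a left
Calabi--Yau structure in the sense of \cite{bd}.

Kuznetsov \cite[Section 5]{kuznetsov} raised the question of boundedness for Calabi--Yau categories
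of a given dimension, and likewise for fractional Calabi--Yau categories. Brav, Gao and Wang
\cite{bgw} have recently settled the case $n=0$ and proved that, as for varieties, $\HH_i(\C)$ always
vanishes for $|i|>n$. Our main result says that there is no bound on the dimensions of the
remaining groups.

\begin{thm}\label{thm:main}
There is an integer $m \ge 1$ with the following property. For every $g>1$ with
$g \equiv 1 \bmod m$, there is a connected smooth and proper Calabi--Yau category $\C_g$ of dimension $4$
with
\[
	\chi(\C_g) = 432(g-1), \qquad \dim \HH^1(\C_g) \ge 2g.
\]
\end{thm}

\begin{cor}\label{cor:main}
For every $n \ge 4$, the total dimension of the Hochschild homology of connected smooth and proper
Calabi--Yau categories of dimension $n$ is unbounded. If $n \neq 5$, then so is the absolute value
of their Euler characteristic.
\end{cor}

For a variety $X$ as above, the Beauville--Bogomolov decomposition implies
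$\dim \HH^1 \le 2n$, and it implies that $\chi=0$ as soon as $\HH^1 \neq 0$. Theorem \ref{thm:main}
shows that both statements fail for categories.

We obtain $\C_g$ from the following category in the way that a K3 surface is obtained from an
Enriques surface. Let $Z$ be the rigid Calabi--Yau threefold which resolves $E^3/\mu_3$, where $E$
is the elliptic curve with an automorphism of order three.

\begin{thm}\label{thm:enriques}
For the same values of $g$, there is a connected smooth and proper dg category $\A_g$ such that:
\begin{enumerate}
	\item its Serre bimodule satisfies $S^2 \simeq [8]$;
	\item it has a semiorthogonal decomposition into $6(g-1)$ copies of $D^b(Z)$, and it is an
	admissible subcategory of the derived category of a smooth projective variety;
	\item $\dim \HH^1(\A_g)=2g$ and $\sum_i(-1)^i\dim\HH^i(\A_g)=144(g-1)$.
\end{enumerate}
\end{thm}

The construction is based on the cancellation of two Euler classes. To a tiling of the hyperbolic
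plane by hexagons we attach a locally finite directed category $\B$ with $S^2\simeq[2]$. A
surface group $\Gamma$ of genus $g$ preserving the tiling acts on $\B$ only up to shifts: its
defining relation acts as $[\pm 6(g-1)]$. This reflects the fact that a closed hyperbolic surface has
no line field. On the other hand, suitable surface groups in $\mathrm{SU}(3,3)$ act on $D^b(Z)$ up to
shifts, with the relation acting as $[\mp 6(g-1)]$. Hence $\Gamma$ acts on $\B \otimes D^b(Z)$, and
$\A_g$ is the orbit category.

The category $\B$ is a deformation of the derived category of a graded gentle algebra, that is, of a
topological Fukaya category of a surface \cite{hkk}. Barmeier, Schroll and Wang \cite{bsw} interpret
deformations of this kind as replacing boundary circles by orbifold points of order two. For graded
surfaces of finite type, the only closed orbifold which arises in their work is the pillowcase. Our
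computation of $S^2$ adapts an idea of Seidel \cite{seidel} and Huybrechts--Thomas \cite{ht}: the square
of the twist in a $2$-spherical object becomes trivial under a deformation which obstructs the
object. Outside of projective geometry, unbounded Betti numbers are known for non-K\"ahler complex
Calabi--Yau threefolds \cite{hs}, and for symplectic Calabi--Yau manifolds \cite{fp}, where they
also come from hyperbolic geometry.

Our results do not cover dimension three (see Remark \ref{rem:three}) or categories with
$\HH^1=0$. We make no claim that the categories $\C_g$, as opposed to $\A_g$, embed into derived
categories of varieties.

The paper is organized as follows. Section \ref{sec:morita} collects what we need about bimodules
and group actions. In Section \ref{sec:plane} we construct $\B$ and determine its Serre functor and
its symmetries. Section \ref{sec:threefold} produces the actions on $D^b(Z)$. The two are combined
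in Section \ref{sec:gluing}, which proves Theorem \ref{thm:enriques}. Section \ref{sec:app} deduces
Theorem \ref{thm:main} and Corollary \ref{cor:main}.

\section{Morita theory and group actions}
\label{sec:morita}

\subsection{Bimodules}

Unless stated otherwise, dg categories are small, $\CC$-linear, and considered up to Morita
equivalence. We identify functors with bimodules, so that $\id$ is the diagonal bimodule. All tensor
products are derived. For a $\T$-bimodule $M$, we write $\HH^*(\T,M)=\Ext^*(\id,M)$ and
$\HH_*(\T,M)$ for Hochschild cohomology and homology with coefficients in $M$.

We call $\T$ {\em proper} if all of its morphism complexes have finite-dimensional total cohomology;
we do not require it to have a generator. The {\em Serre bimodule} $S=S_\T$ is the linear dual of
the diagonal. For every bimodule $M$, adjunction gives
\begin{equation}\label{eq:duality}
	\Ext^i(M,S) \cong \HH_i(\T,M)^*.
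\end{equation}

The Morita autoequivalences of $\T$ form a grouplike space $\mathbf{Aut}(\T)$, whose group of
components we denote by $\Aut(\T)$. By \cite[Section 8]{toen}, its fundamental group is
$\HH^0(\T)^\times$ and its $i$th homotopy group is $\HH^{1-i}(\T)$ for $i\ge2$.

\subsection{Orbit categories}

An {\em action} of a group $G$ on $\T$ is a pointed map $BG \to B\mathbf{Aut}(\T)$. After replacing
$\T$ by a Morita equivalent category, we may assume that the action is strict
\cite[1.3.4.25]{lurie}. The {\em orbit category} $\T/G$ has the objects of $\T$ and the morphism
complexes
\[
	(\T/G)(x,y) = \bigoplus_{h\in G}\T(x,hy).
\]
A bimodule over $\T/G$ is a $(G\times G)$-equivariant $\T$-bimodule. Induction from the diagonal
subgroup sends a $G$-equivariant $\T$-bimodule $M$ to a $\T/G$-bimodule $M/G$. This operation
preserves the diagonal bimodule and tensor products.

\begin{lem}\label{lem:orbit}
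Let $\T$ be proper. Assume that, for all objects $x,y$, the complex $\T(x,hy)$ is acyclic for all
but finitely many $h\in G$. Then $\T/G$ is proper, its Serre bimodule is $S_\T/G$, and its Hochschild
cochain complex is the complex of homotopy invariants
\[
	\Bigl(\,\prod_{h\in G}\RHom(\id,h)\Bigr)^{\mathrm hG}.
\]
\end{lem}
\begin{proof}
Properness is clear. The linear dual of the bimodule induced from $\id$ is the bimodule coinduced
from $S_\T$. The assumption says that the natural map from the induced to the coinduced bimodule is
a quasi-isomorphism. Finally, adjunction identifies the Hochschild cochain complex of $\T/G$ with
$\RHom(\id,\bigoplus_h h)^{\mathrm hG}$, and $\bigoplus_h h\to\prod_h h$ is again a
quasi-isomorphism.
\end{proof}

For finite groups we use the following standard facts; see \cite[Proposition 3.15]{bp},
\cite{perry} and \cite{gj}.

\begin{prop}\label{prop:finite}
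Let a finite abelian group $G$ act on a smooth and proper dg category $\T$. Then $\T/G$ is smooth and
proper, and
\[
	\HH^*(\T/G)\cong\bigoplus_{h\in G}\HH^*(\T,h)^G,\qquad
	\HH_*(\T/G)\cong\bigoplus_{h\in G}\HH_*(\T,h)_G.
\]
The cup and cap products respect these $G$-gradings. The element $h$ acts trivially on
$\HH_*(\T,h)$.
\end{prop}

In the last statement, a homotopy from the action of $h$ to the identity is given by Connes'
operator on the twisted Hochschild complex.

\subsection{Euler numbers}

By a {\em surface group} we mean the fundamental group
\[
	\Gamma=\Bigl\langle \alpha_1,\beta_1,\dots,\alpha_g,\beta_g \Bigm| \prod_i[\alpha_i,\beta_i]\Bigr\rangle
\]
of a closed oriented surface of genus $g\ge2$. For every $k\ge1$, it has a subgroup of index $k$,
and such a subgroup has genus $1+k(g-1)$.

Let $\widehat G$ be a central extension of a group $G$ by $\ZZ$, and let $\rho:\Gamma\to G$ be a
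homomorphism. If we lift the images of the generators to $\widehat G$, then the product of commutators
becomes an integer, the {\em Euler number} of $\rho$. Up to a universal sign, it is the pullback of
the extension class evaluated on the fundamental class. Restriction to a subgroup of index $k$
therefore multiplies it by $k$, and reversal of the orientation changes its sign.

\begin{lem}\label{lem:split}
A surjection $p:G\to\Gamma$ onto a surface group with finite kernel $F$ splits over a subgroup of
finite index.
\end{lem}
\begin{proof}
The centralizer of $F$ has finite index in $G$. Replacing $G$ by this centralizer and $\Gamma$ by its
image, we may assume that $F$ is central. The class of the extension in $H^2(\Gamma,F)\cong F$
vanishes on every subgroup of index $|F|$.
\end{proof}

\section{A directed category on the hyperbolic plane}
\label{sec:plane}

\subsection{The tiling}

The half-turns about the midpoints of the sides of a regular hyperbolic hexagon with angles $\pi/3$
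generate a Fuchsian group
\[
	\Pi=\langle s_1,\dots,s_6 \mid s_1^2,\dots,s_6^2,\ s_1s_2\cdots s_6\rangle
\]
of orbifold Euler characteristic $-1$. Its abelianization is $(\ZZ/2)^6/\langle(1,\dots,1)\rangle$. Every
nontrivial torsion element is conjugate to some $s_i$, so the commutator subgroup $\Pi'$ is
torsion-free. A subgroup $\Gamma\subset\Pi'$ of finite index $N$ in $\Pi$ is thus a surface group
with $N=2g-2$.

We work with the tiling dual to the tiling by translates of the hexagon. Its vertices are the
elements $v\in\Pi$. The vertices $v$ and $vs_i$ are joined by an edge $(v,i)=(vs_i,i)$ of
{\em colour} $i$. For each vertex $v$ there is one face, with vertices $v_i=vs_1\cdots s_i$ for
$1\le i\le6$, so that $v_6=v$.

For every vertex $v$ and $1\le i<j\le6$ we introduce an {\em arrow at $v$},
\[
	a^v_{ij}:(v,i)\longrightarrow(v,j).
\]
Two edges are joined by at most one arrow. A {\em chain} is a sequence of composable arrows. Since
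arrows increase the colour, chains have length at most five. A {\em vertex chain} is a chain whose
arrows are all at the same vertex. The {\em face chain} of $v$ consists of the five arrows
\[
	b^v_i=a^{v_i}_{i,i+1},\qquad 1\le i\le5.
\]
It runs from $(v,1)$ to $(v,6)$ around the face of $v$. Its four intermediate edges do not
contain $v$.

\begin{lem}\label{lem:chains}
Let $e_0\to\dots\to e_k$ be a chain with $k\ge0$, and let $\gamma\in\Pi'$. If the edges $e_0$ and
$\gamma e_k$ have a vertex in common, then $\gamma=1$ and the chain is a vertex chain or a face chain.
\end{lem}
\begin{proof}
Let $i_0<\dots<i_k$ be the colours of the edges, and let the $l$th arrow be at the vertex $w_l$. Let
$w_0$ be a common vertex of $e_0$ and $\gamma e_k$, and put $w_{k+1}=\gamma^{-1}w_0$. Both $w_l$ and
$w_{l+1}$ lie on $e_l$, so $w_{l+1}=w_ls_{i_l}^{\epsilon_l}$ with $\epsilon_l\in\{0,1\}$. Hence
\[
	s_{i_0}^{\epsilon_0}\cdots s_{i_k}^{\epsilon_k}=w_0^{-1}\gamma^{-1}w_0\in\Pi'.
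\]
In view of the abelianization, the word on the left is empty or equal to $s_1\cdots s_6$. In both
cases $\gamma=1$. In the first case we have a vertex chain, and in the second the face chain of
$w_0$.
\end{proof}

We organize these chains into a cell complex $Y$. Its $0$-cells are the edges of the tiling. For every
vertex $v$ it contains a $5$-simplex on $(v,1),\dots,(v,6)$, so that its $1$-cells are the arrows
and its simplices are the vertex chains. For every $v$, we further attach a hexagon with boundary
$b^v_1+\dots+b^v_5-a^v_{16}$. Retracting each $5$-simplex onto the six segments which join its barycentre
to its vertices gives a $\Pi$-equivariant homotopy equivalence from $Y$ to the tiled plane. In
particular, $Y$ is contractible. The hexagons correspond to the faces. They are oriented
coherently, because $\Pi$ permutes them transitively and preserves the orientation of the plane.

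The $2$-cochain on $Y$ with value $0$ on the triangles and value $3$ on the hexagons is a cocycle. We
write it as $d\delta$ for a fixed integral $1$-cochain $\delta$. Thus
\begin{equation}\label{eq:degrees}
	\delta(a^v_{ik})=\delta(a^v_{ij})+\delta(a^v_{jk}),\qquad
	\delta(a^v_{16})=\sum_{i=1}^5\delta(b^v_i)-3.
\end{equation}

\subsection{The category and its rigidity}

\begin{defi}
Let $R$ be a commutative $\CC$-algebra and $t\in R$. We define a minimal, strictly unital
$A_\infty$-category $B_{R,t}$ over $R$. Its objects are the edges of the tiling. Its morphism
modules are free on the identities and the arrows, where an arrow $a$ has degree $\delta(a)$. The
products of arrows are
\begin{equation}\label{eq:products}
	m_2(a^v_{jk},a^v_{ij})=a^v_{ik},\qquad m_5(b^v_5,\dots,b^v_1)=t\,a^v_{16},
\end{equation}
and all other products of arrows vanish. We put $B=B_{\CC,1}$ and denote by $\B$ the dg category of
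perfect left $B$-modules.
\end{defi}

The product $m_2$ is associative. The $A_\infty$-relations involving $m_5$ have at least six inputs,
so one input is an identity, and they hold by strict unitality. For an edge $e$ we have the
left modules
\[
	P_e=B_{R,t}(e,-),\qquad I_e=\Hom_R(B_{R,t}(-,e),R).
\]

\begin{prop}\label{prop:rigid}
\begin{enumerate}
	\item Let $F$ be a field containing $\CC$. Every minimal, strictly unital $A_\infty$-structure on
	the graded morphism spaces of $B\otimes F$ for which the left-hand sides in
	\eqref{eq:products} are all nonzero is isomorphic to $B\otimes F$ by a rescaling of the arrows.
	\item If $\phi\in\Aut(\B)$ satisfies $\phi(P_e)\simeq P_e$ for all $e$, then $\phi\simeq\id$.
	\item We have $\HH^*(\B)=\CC$, concentrated in degree $0$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider a nonzero homogeneous map which assigns a morphism $e_0\to e_k$ to a chain
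$e_0\to\dots\to e_k$. By Lemma \ref{lem:chains} and \eqref{eq:degrees}, either the chain is a vertex
chain and the map has degree $0$, or the chain is a face chain and the map has degree $-3$.

(1) Since $m_k$ has degree $2-k$, the only possible products of arrows are those in
\eqref{eq:products}, with other coefficients. These coefficients form a $2$-cochain on $Y$ with
values in $F^\times$. It is a cocycle by associativity, and hence a coboundary.

(2) The functor $\phi$ is induced by a strictly unital $A_\infty$-automorphism $(f_k)$ of $B$ which
fixes all objects. The component $f_k$ has degree $1-k$. For $k\ge2$ this is not $0$, and for $k=5$
it is not $-3$, so $f_k=0$ for $k\ge2$. The component $f_1$ rescales the arrows and respects
\eqref{eq:products}, so it is a $1$-cocycle on $Y$ with values in $\CC^\times$. A $0$-cochain bounding
this cocycle is an isomorphism with the identity functor.

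(3) The normalized Hochschild cochain complex is a product of lines. There is one line in degree $k$
for each $k$-simplex of $Y$, and one line in degree $5-3=2$ for each hexagon. The part of the
differential coming from $m_2$ is the simplicial coboundary. The part coming from $m_5$ vanishes on
cochains of length $0$ by unitality, and on cochains of length at least $2$ because there are no chains
of length six. On a cochain which multiplies each arrow $a$ by $\lambda(a)$, its value on the face
chain of $v$ has coefficient $\pm(\sum_i\lambda(b^v_i)-\lambda(a^v_{16}))$. Up to the signs of the basis
elements, we have found the cellular cochain complex of $Y$.
\end{proof}

\subsection{The Serre functor}

Let $R$ be a field or the ring $\CC[[t]]$. A module $X$ over $B_{R,t}$ is perfect if and only if
$\bigoplus_e H^*(X(e))$ is finitely generated over $R$. Indeed, let $L_e$ be the module with value $R$
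at $e$ and $0$ elsewhere. The filtration by colours shows that every module with finitely generated
cohomology lies in the thick subcategory generated by the $L_e$ in its support. Applied to the
kernel of $P_e\to L_e$, this shows by descending induction on the colour that $L_e$ is perfect.

Tensoring with the $R$-linear dual of the diagonal therefore defines an endofunctor $S$ of the
category of perfect modules. It satisfies $S(P_e)=I_e$ and commutes with base change. Over a field it
is a Serre functor, and hence fully faithful. The $I_e$ generate the $L_e$ by ascending induction on
the colour, so it is an equivalence. We put $\nu=S[-1]$.

\begin{thm}\label{thm:serre}
The Serre bimodule of $\B$ satisfies $S^2\simeq[2]$.
\end{thm}

For the proof we degenerate $B$ to the ordinary graded category $B_0=B_{\CC,0}$. Let $U(v,i)$ be the
$B_0$-module with basis $x_i,\dots,x_6$, where $x_j$ lies over the edge $(v,j)$. We have
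$a^v_{jk}x_j=x_k$, and the arrows at other vertices act by zero. This determines the grading up to a
shift. We put $M_v=U(v,1)$.

\begin{lem}\label{lem:gentle}
The following hold over $B_0$.
\begin{enumerate}
	\item For every vertex $v$, we have $\nu(M_v)\simeq M_v[1]$.
	\item Let $e$ be an edge with vertices $v$ and $w$, and grade $M_v$ and $M_w$ so that their values
	at $e$ lie in degree $0$. Then $\nu(P_e)$ is the fibre of a map $c:P_e\to M_v\oplus M_w$ whose two
	components are nonzero.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The kernel of the surjection $P_{(u,i)}\to U(u,i)$ is $U(us_i,i+1)$ for $i<6$, and it is zero for
$i=6$. Let $e_1\to\dots\to e_6$ be the face chain of $v$. We find that $M_v$ is resolved by
\[
	P_{e_6}\longrightarrow P_{e_5}\longrightarrow\dots\longrightarrow P_{e_1},
\]
where the maps are induced by the $b^v_i$ and we have suppressed shifts of the grading. If $x_1$ has
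degree $0$, then the leftmost term is $P_{e_6}[-\sum_i\delta(b^v_i)]$. The functor $S$ sends this complex
to $I_{e_6}\to\dots\to I_{e_1}$. This is the linear dual of the analogous resolution of the right module
$M_v^*$, obtained by going around the face in the opposite direction. It is therefore exact except
at its left end, and the kernel of $I_{e_6}\to I_{e_5}$ is $M_v[\delta(a^v_{16})]$. By
\eqref{eq:degrees},
\[
	S(M_v)\simeq M_v\Bigl[5-\sum_i\delta(b^v_i)+\delta(a^v_{16})\Bigr]=M_v[2].
\]

(2) Let $i$ be the colour of $e$, and let $c$ send the identity of $e$ to $(x_i,-x_i)$. This map is
injective, and it is bijective over the edges of colour greater than $i$. Its cokernel has as a
basis the elements $x_j$ with $j\le i$ of both modules, with the two elements $x_i$ identified. This
is the module $I_e$.
\end{proof}

Now let $R=\CC[[t]]$ and $B_R=B_{R,t}$. We denote by $j^*=-\otimes_R\CC$ the derived reduction from
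$B_R$-modules to $B_0$-modules, and by $j_*$ its right adjoint. The next lemma expresses that $M_v$
is obstructed to first order.

\begin{lem}\label{lem:obstructed}
The counit $p_v:j^*j_*M_v\to M_v$ has fibre $M_v[1]$, and it has no section in the derived
category.
\end{lem}
\begin{proof}
Let $\Lambda=R\oplus R\varepsilon$ be the Koszul complex with $|\varepsilon|=-1$ and $d\varepsilon=t$. We
make $\widetilde M=M_v\otimes\Lambda$ into a strictly unital $A_\infty$-module over $B_R$. The
differential $m_1$ comes from $\Lambda$, and the action $m_2$ comes from $M_v$. The only higher
operation is
\[
	m_6(b^v_5,\dots,b^v_1,x_1)=\pm\,\varepsilon x_6.
\]
The only $A_\infty$-relation which is not immediate requires $m_6(b^v_5,\dots,b^v_1,-)$ to be a
nullhomotopy of the action of $t\,a^v_{16}$. It holds for a suitable choice of the sign.

The projection $\widetilde M\to j_*M_v$ is a quasi-isomorphism, and $\widetilde M$ is free of finite
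rank over $R$. Hence $p_v$ is the projection
\[
	\widetilde M/t\widetilde M=M_v\oplus\varepsilon M_v\longrightarrow M_v,
\]
whose kernel is $M_v[1]$. A section would be represented by an $A_\infty$-morphism
$f:M_v\to\widetilde M/t\widetilde M$ with $f_1(x_1)=x_1$. Consider the equation for $f$ on the input
$(b^v_5,\dots,b^v_1,x_1)$. Both modules have zero differential and vanish over the intermediate edges
of the face chain. All products of consecutive arrows $b^v_i$ vanish in $B_0$, and $m_6=0$ on $M_v$.
The equation thus reduces to $m_6(b^v_5,\dots,b^v_1,f_1(x_1))=0$, which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:serre}]
Fix an edge $e$ with vertices $v$ and $w$. Write $P^R$ and $P^0$ for the module $P_e$ over $B_R$ and
$B_0$, respectively. Let $c:P^0\to M=M_v\oplus M_w$ be as in Lemma \ref{lem:gentle}, and let $X$ be
the fibre of the adjoint map $P^R\to j_*M$. This is a perfect $B_R$-module. We claim that
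\begin{equation}\label{eq:claim}
	j^*X\simeq\nu^2(P^0).
\end{equation}
The map $c$ is the composite of $P^0\to j^*j_*M$, which has fibre $j^*X$, and of the counit
$p=p_v\oplus p_w$. The octahedral axiom gives a fibre sequence
\[
	j^*X\longrightarrow\fib(c)\overset{\alpha}{\longrightarrow}\fib(p)=M_v[1]\oplus M_w[1]
\]
such that the composite of $M[-1]\to\fib(c)$ with $\alpha$ is the connecting map of $p$. By Lemma
\ref{lem:obstructed}, the connecting maps of $p_v$ and $p_w$ are nonzero. Hence both components of
$\alpha$ are nonzero. By Lemma \ref{lem:gentle}, we may regard $\alpha$ as a map
$\nu(P^0)\to\nu(M_v)\oplus\nu(M_w)$. The space
$\Hom(\nu P^0,\nu M_v)\cong\Hom(P^0,M_v)$ is one-dimensional, and the same holds for $w$. After
rescaling the two summands, we therefore have $\alpha=\nu(c)$. It follows that
$j^*X\simeq\nu(\fib(c))\simeq\nu^2(P^0)$, proving \eqref{eq:claim}.

The complex $\RHom(\nu^2P^R,X)$ is perfect over $R$. By \eqref{eq:claim}, its reduction modulo $t$ is
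$\RHom(P^0,P^0)=\CC$. The complex is thus quasi-isomorphic to $R$, and a generator is a map
$\nu^2(P^R)\to X$ whose reduction is an isomorphism. By Nakayama's lemma, it is an isomorphism.

We now pass to $F=\CC((t))$. Since $j_*M$ is torsion, we obtain $\nu^2(P_e)\simeq P_e$ over $B_{F,t}$.
By Proposition \ref{prop:rigid}(1), the same holds over $B\otimes F$. Morphisms between perfect
modules commute with field extension, so the space $\Hom(P_e,\nu^2P_e)$ over $B$ is one-dimensional. A
generator becomes an isomorphism over $F$ and is therefore an isomorphism. Since $e$ was arbitrary,
Proposition \ref{prop:rigid}(2) gives $\nu^2\simeq\id$.
\end{proof}

\subsection{Symmetries}

Let $\widehat\Pi\subset\Aut(\B)$ be the group of those $\phi$ for which there are $\gamma\in\Pi$ and
integers $n_e$ with
\[
	\phi(P_e)\simeq P_{\gamma e}[n_e]\qquad\text{for all }e.
\]
The element $\gamma$ and the $0$-cochain $n$ on $Y$ are determined by $\phi$. We call $\phi$ a
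{\em lift} of $\gamma$.

\begin{prop}\label{prop:symmetries}
\begin{enumerate}
	\item The group $\widehat\Pi$ is a central extension of $\Pi$ by the group $\ZZ$ of shifts.
	\item Let $\Gamma\subset\Pi'$ be a subgroup of finite index and of genus $g$. Then the inclusion
	$\Gamma\to\Pi$ has Euler number $\pm6(g-1)$.
	\item The abelianization of $\widehat\Pi$ is finite.
	\item If $\phi$ is a lift of an element $\gamma\ne1$ of $\Pi'$, then $\HH^*(\B,\phi)=0$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The objects $P_{\gamma e}[n_e]$ have the same graded morphism spaces as the objects $P_e$ if and
only if
\begin{equation}\label{eq:lift}
	dn=\delta-\gamma^*\delta.
\end{equation}
The right-hand side is closed because $d\delta$ is $\Pi$-invariant. So there is a solution $n$, unique
up to a constant. The objects $P_{\gamma e}[n_e]$ generate $\B$, and their products agree with
\eqref{eq:products} up to signs. By Proposition \ref{prop:rigid}(1), every solution comes from an
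autoequivalence, which is unique by Proposition \ref{prop:rigid}(2).

(2) Fix a $0$-cell $o$ of $Y$. For a path $p$ in the $1$-skeleton from $o$ to $\gamma o$, where
$\gamma\in\Gamma$, let $\phi_p$ be the lift of $\gamma$ with $n_o=-\delta(p)$. If $q$ is another such
path, then \eqref{eq:lift} shows that the integer $n_o$ of $\phi_p\phi_q$ is
\[
	-\delta(q)+\bigl(-\delta(p)+\delta(q)-\delta(\gamma q)\bigr)=-\delta(p)-\delta(\gamma q).
\]
Hence $p\mapsto\phi_p$ is a homomorphism from the fundamental group of the $1$-skeleton of
$\Gamma\backslash Y$ to $\widehat\Pi$ which lifts the projection to $\Gamma$. Choose loops representing
the standard generators of $\Gamma$. Their product of commutators lifts to a closed path $p$ in $Y$,
and the Euler number is $-\delta(p)$. The path $p$ bounds a $2$-chain $\sigma$ which projects to a
fundamental cycle of $\Gamma\backslash Y$. This cycle contains each of the $2g-2$ hexagons with the
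same coefficient $\pm1$. Thus $\delta(p)=d\delta(\sigma)=\pm3(2g-2)$.

(3) The abelianization of $\Pi$ is finite, and by (2) a nonzero shift is a product of commutators.

(4) The normalized Hochschild cochain complex has a finite filtration by the length of chains. Its
graded pieces are products, indexed by chains $e_0\to\dots\to e_k$, of complexes whose cohomology is a
shift of $B(e_0,\gamma^{\pm1}e_k)$. These spaces vanish by Lemma \ref{lem:chains}.
\end{proof}

\section{Autoequivalences of a rigid Calabi--Yau threefold}
\label{sec:threefold}

Let $\zeta$ be a primitive cube root of unity, and put
\[
	K=\QQ(\zeta),\qquad E=\CC/\ZZ[\zeta],\qquad A=E^3.
\]
The group $\mu_3$ acts on $A$ by scalars. Blowing up the $27$ singular points of $A/\mu_3$ gives a
Calabi--Yau threefold $Z$ with $h^{1,0}=h^{2,0}=h^{2,1}=0$ and $h^{1,1}=36$ \cite{beauville}. By
\cite{bkr}, the category $\D=D^b(Z)$ is equivalent to the $\mu_3$-equivariant derived category of $A$.
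Its nonzero Hochschild homology groups $\HH_{-3},\HH_0,\HH_3$ have dimensions $1,74,1$, and so do its
nonzero Hochschild cohomology groups $\HH^0,\HH^3,\HH^6$. In particular, $\chi(\D)=72$.

\subsection{The abelian threefold}

We identify $A$ with its dual $\widehat A$ by means of the product polarization. Let $\U$ be the
unitary group over $\QQ$ of the hyperbolic Hermitian form
\[
	\sqrt{-3}\begin{pmatrix}0&1\\-1&0\end{pmatrix}\qquad\text{on}\quad V=K^3\oplus K^3.
\]
Then $\U(\RR)\cong\mathrm U(3,3)$, and $\U(\ZZ)=\U(\QQ)\cap\mathrm{GL}_6(\ZZ[\zeta])$ is the group of
symplectic automorphisms of $A\times\widehat A$.

Let $D_A\subset\mathrm{NS}(A)\otimes\CC$ be the set of classes with ample imaginary part. For
$u=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\U(\RR)$ and $\tau\in D_A$, put
\[
	\Delta(u)(\tau)=\deg(a+b\tau)\in\CC^\times,
\]
where the degree of endomorphisms of $A$ is extended to a polynomial function on
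$\mathrm{End}(A)\otimes\CC$. This is an automorphy factor for the action of $\U(\RR)$ on $D_A$. The
pairs $(u,f)$, where $f$ is a holomorphic function on $D_A$ with $\exp(2\pi if)=\Delta(u)$, form a
covering group $U^\Delta$ of $\U(\RR)$ with central kernel $\ZZ$.

\begin{thm}[Orlov {\cite[Section 4]{orlov:abelian}}, Polishchuk {\cite[Section 2.3]{polishchuk}}]
\label{thm:op}
The translations and the line bundles of degree zero form a normal subgroup $A\times\widehat A$ of
$\Aut(D^b(A))$. The quotient $\widetilde U$ is a central extension of $\U(\ZZ)$ by the group $\ZZ$ of
shifts. Up to the choice of a generator of $\ZZ$, this extension is the restriction of $U^\Delta$.
\end{thm}

Let $\mathbf{SU}(\ZZ)\subset\U(\ZZ)$ denote the subgroup of matrices of determinant one.

\begin{prop}\label{prop:maximal}
Let $\epsilon\in\{\pm1\}$. Every surface group has a subgroup $\Gamma$ of finite index, say of genus
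$g$, which admits a homomorphism $\Gamma\to\mathbf{SU}(\ZZ)$ of Euler number $6\epsilon(g-1)$ with
respect to $\widetilde U$.
\end{prop}
\begin{proof}
The special unitary group of the first standard hyperbolic plane in $V\otimes\RR$ is
$\mathrm{SL}_2(\RR)$. Let $u_\theta$ be the rotation by $\theta$ in this group, and let $\tau$ be $i$
times the product polarization. Since $\deg\operatorname{diag}(x,1,1)=x^2$ for $x\in\ZZ$, we have
\[
	\Delta(u_\theta)(\tau)=(\cos\theta\pm i\sin\theta)^2.
\]
The restriction of $U^\Delta$ to $\mathrm{SL}_2(\RR)$ is therefore the pushout of the universal
cover along $\pm2:\ZZ\to\ZZ$. A torsion-free cocompact lattice of genus $g$ in $\mathrm{SL}_2(\RR)$ has
Euler number $\pm(g-1)$ with respect to the universal cover \cite{milnor}, and hence $\pm2(g-1)$ with
respect to $U^\Delta$.

Hermitian forms over $K$ are classified by their rank, their signature, and their determinant modulo
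norms \cite{landherr}. Since $2\cdot5\cdot10$ is a square, there is an orthogonal decomposition
\[
	V=V_1\perp V_2\perp V_3,\qquad V_1=\langle1,-2\rangle,\quad V_2=\langle1,-5\rangle,\quad
	V_3=\langle1,-10\rangle.
\]
The primes $2$ and $5$ are inert in $K$. Thus $2$, $5$ and $10$ are not norms, and each $V_j$ is
anisotropic. The groups $G_j=\mathrm{SU}(V_j)\subset\U$ commute with each other. By Witt's theorem, each
$G_j(\RR)$ is conjugate in $\U(\RR)$ to the above $\mathrm{SL}_2(\RR)$. As $G_j$ is anisotropic, the
arithmetic group $G_j(\QQ)\cap\U(\ZZ)$ is a cocompact lattice in $G_j(\RR)$ \cite{bhc}. Choose a
torsion-free subgroup $\Gamma_j$ of finite index in it.

After passing to subgroups of finite index, we may assume that the given surface group $\Gamma$ and
the three groups $\Gamma_j$ have the same genus $g$. Choose isomorphisms $\rho_j:\Gamma\to\Gamma_j$.
Composing with orientation-reversing automorphisms where necessary, we arrange that each $\rho_j$ has
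Euler number $2\epsilon(g-1)$. Put $\rho=\rho_1\rho_2\rho_3$. The identity components of the preimages
of the $G_j(\RR)$ in $U^\Delta$ commute with each other, since their commutators vary continuously in
$\ZZ$. Choosing all lifts in these components, we see that the three Euler numbers add up.
\end{proof}

\subsection{Descent to the threefold}

\begin{prop}\label{prop:descent}
There is a group $H$ with a central subgroup $\ZZ$ and a homomorphism $H\to\Aut(\D)$ sending
$1\in\ZZ$ to $[1]$, such that the following hold.
\begin{enumerate}
	\item Let $\epsilon\in\{\pm1\}$. Every surface group has a subgroup $\Gamma$ of finite index, say of
	genus $g$, with a homomorphism $\Gamma\to H/\ZZ$ of Euler number $6\epsilon(g-1)$.
	\item The abelianization of $H$ is finite.
\end{enumerate}
\end{prop}
\begin{proof}
Let $z\in\Aut(D^b(A))$ be induced by multiplication by $\zeta$, and let $C$ be its centralizer. We
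claim that $C\to\widetilde U$ is surjective with finite kernel. The image of $z$ in $\U(\ZZ)$ is a
scalar matrix, and hence central. Thus, for $\phi\in\Aut(D^b(A))$, the elements $\phi z\phi^{-1}$ and
$z$ differ in $\widetilde U$ by a shift. This shift is trivial because both have order three. So
$\phi z\phi^{-1}=xz$ with $x\in A\times\widehat A$. The endomorphism $1-z$ of $A\times\widehat A$ is an
isogeny. Writing $x=(1-z)y$, we find that $y^{-1}\phi\in C$. The kernel of $C\to\widetilde U$ is the
kernel of this isogeny, and the claim follows.

Let $C'$ be the group of isomorphism classes of kernels of autoequivalences of $D^b(A)$, equipped with
a linearization for the diagonal action of $\mu_3$ on $A\times A$. By \cite[Section 2]{ploog}, such
kernels act on the equivariant derived category, which gives a homomorphism $C'\to\Aut(\D)$, and there
is an exact sequence
\[
	1\longrightarrow\Hom(\mu_3,\CC^\times)\longrightarrow C'\longrightarrow C\longrightarrow
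	H^2(\mu_3,\CC^\times)=0.
\]
Let $H\subset C'$ be the preimage of $\mathbf{SU}(\ZZ)$, and let $\ZZ\subset H$ be the group of shifts
of the identity kernel. Then $H/\ZZ\to\mathbf{SU}(\ZZ)$ is surjective with finite kernel, and
$H\to\widetilde U$ is the identity on shifts. By Lemma \ref{lem:split}, the homomorphism of
Proposition \ref{prop:maximal} lifts to $H/\ZZ$ on a subgroup of finite index. This proves (1).

The group $\mathbf{SU}(\ZZ)$ is a lattice in the simple Lie group $\mathrm{SU}(3,3)$ of real rank three,
so its abelianization is finite \cite{kazhdan}. Hence the same holds for $H/\ZZ$. By (1), a nonzero
element of $\ZZ$ is a product of commutators in $H$. This proves (2).
\end{proof}

\section{Gluing over closed surfaces}
\label{sec:gluing}

\subsection{Cancellation of the Euler classes}

Put $\T=\B\otimes\D$. This category is proper, and Theorem \ref{thm:serre} gives $S_\T^2\simeq[8]$. Since
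$\D$ is smooth and proper, we have the K\"unneth formula
\begin{equation}\label{eq:kunneth}
	\HH^*(\T,\phi\otimes\psi)\cong\HH^*(\B,\phi)\otimes\HH^*(\D,\psi)
\end{equation}
for $\phi\in\Aut(\B)$ and $\psi\in\Aut(\D)$. In particular, $\HH^*(\T)\cong\HH^*(\D)$ by Proposition
\ref{prop:rigid}(3).

\begin{prop}\label{prop:action}
There is a subgroup $\Gamma_0\subset\Pi'$ of finite index and an action of $\Gamma_0$ on $\T$ such
that:
\begin{enumerate}
	\item each $\gamma\in\Gamma_0$ acts as $\phi_\gamma\otimes\psi_\gamma$, where
	$\phi_\gamma\in\widehat\Pi$ is a lift of $\gamma$ and $\psi_\gamma\in\Aut(\D)$;
	\item there is an isomorphism $S^2_\T\simeq[8]$ of $\Gamma_0$-equivariant bimodules.
\end{enumerate}
\end{prop}
\begin{proof}
Fix an orientation of the hyperbolic plane, and thereby of all subgroups of finite index in $\Pi'$.
By Propositions \ref{prop:symmetries}(2) and \ref{prop:descent}(1), there is such a subgroup
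$\Gamma$ with a homomorphism $\rho:\Gamma\to H/\ZZ$ whose Euler number is opposite to that of
$\Gamma\to\Pi$. Lift the standard generators of $\Gamma$ to $\widehat\Pi$, lift their images under
$\rho$ to $H$, and apply the homomorphism
\[
	\otimes:\widehat\Pi\times H\longrightarrow\Aut(\T).
\]
The product of commutators is sent to $[k]\otimes[-k]\simeq\id$, where $k=\pm6(g-1)$. We obtain a
homomorphism $\Gamma\to\Aut(\T)$ satisfying (1). As $B\Gamma$ is a two-dimensional cell complex, this
homomorphism is induced by a map $B\Gamma\to B\mathbf{Aut}(\T)$, that is, by an action.

The Serre bimodule is natural with respect to Morita equivalences. Hence $\Aut(\T)$ acts by a character
on the line
\[
	L=\Hom(\id,S_\T^2[-8])\cong\HH^0(\T)=\CC.
\]
By Propositions \ref{prop:symmetries}(3) and \ref{prop:descent}(2), this character takes only finitely
many values on $\widehat\Pi\times H$. It is therefore trivial on a subgroup $\Gamma_0\subset\Gamma$ of
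finite index. The complex $\RHom(\id,S_\T^2[-8])$ has no cohomology in negative degrees, so the zeroth
cohomology of its homotopy invariants is $L^{\Gamma_0}=L$. A generator of $L$ thus lifts to a morphism
of equivariant bimodules, which proves (2).
\end{proof}

\subsection{The orbit category}

Let $m+1$ be the genus of $\Gamma_0$. Given $g>1$ with $g\equiv1\bmod m$, choose a subgroup
$\Gamma\subset\Gamma_0$ of genus $g$, and define
\[
	\A_g=\T/\Gamma.
\]

\begin{proof}[Proof of Theorem \ref{thm:enriques}]
The category $\T$ is generated by the objects $P_e\otimes x$ with $x\in\D$. Up to a shift, we have
\begin{equation}\label{eq:homs}
	\T\bigl(P_e\otimes x,\gamma(P_{e'}\otimes y)\bigr)\simeq B(\gamma e',e)\otimes\D(x,\psi_\gamma y).
\end{equation}
For fixed $e$ and $e'$, this vanishes for all but finitely many $\gamma\in\Gamma$. So Lemma
\ref{lem:orbit} applies, and $\A_g$ is proper. By Proposition \ref{prop:action}(2),
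\[
	S^2_{\A_g}\simeq(S_\T/\Gamma)^2\simeq S_\T^2/\Gamma\simeq[8],
\]
which proves (1).

The group $\Gamma$ acts freely on the edges of the tiling. It has $2g-2$ orbits of vertices, and hence
$6(g-1)$ orbits of edges. Choose a representative $e$ of each orbit. Since there are no arrows between
edges of the same colour, \eqref{eq:homs} shows that
\[
	\D\longrightarrow\A_g,\qquad x\longmapsto P_e\otimes x
\]
is fully faithful. For distinct representatives $e$ and $e'$, there are no morphisms from the image
belonging to $e$ to the image belonging to $e'$ unless $e'$ has smaller colour than $e$. These images
generate $\A_g$, so they form a semiorthogonal decomposition. By Orlov's gluing theorem
\cite[Theorem 4.15]{orlov:gluing}, a proper dg category with a finite semiorthogonal decomposition into
admissible subcategories of derived categories of smooth projective varieties is itself such an
admissible subcategory. In particular, it is smooth. This proves (2).

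By \eqref{eq:kunneth} and Proposition \ref{prop:symmetries}(4), we have $\HH^*(\T,\gamma)=0$ for
$\gamma\ne1$. Lemma \ref{lem:orbit} therefore yields a spectral sequence
\[
	H^p(\Gamma,\HH^q(\D))\Longrightarrow\HH^{p+q}(\A_g).
\]
Its nonzero terms have $0\le p\le2$ and $q\in\{0,3,6\}$, and $\Gamma$ acts trivially on $\HH^0(\D)=\CC$.
Thus $\A_g$ is connected, and $\HH^1(\A_g)=H^1(\Gamma,\CC)$ has dimension $2g$. Finally,
\[
	\sum_i(-1)^i\dim\HH^i(\A_g)=(2-2g)(1-74+1)=144(g-1).\qedhere
\]
\end{proof}

\begin{rem}\label{rem:three}
With $r$-gons in place of hexagons, the Euler number in Proposition \ref{prop:symmetries} becomes
$\pm\frac{4(r-3)}{r-4}(g-1)$. Its absolute value always exceeds $4(g-1)$, which is what the method of
Proposition \ref{prop:maximal} gives for an abelian surface. This is why our construction needs
coefficients of dimension three, and does not produce examples of total dimension three.
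\end{rem}

\section{Applications}
\label{sec:app}

\subsection{Calabi--Yau covers}

The following is a version of the canonical cover of an Enriques surface. Cyclic covers of fractional
Calabi--Yau categories are also used in \cite[Section 3]{bgw}.

\begin{prop}\label{prop:cover}
Let $\A$ be a connected smooth and proper dg category with $S^2\simeq[2n]$, and assume that
$\HH_i(\A)=0$ for $i\le-n$. Put $\iota=S[-n]$. Then there is a connected smooth and proper Calabi--Yau
category $\C$ of dimension $n$ with
\[
	\HH_i(\C)\cong\HH_i(\A)_\iota\oplus\HH^{i+n}(\A)^*,
\]
where the subscript denotes coinvariants. Its Euler characteristic is
\[
	\chi(\C)=\frac12\chi(\A)+\frac32(-1)^n\sum_i(-1)^i\dim\HH^i(\A).
\]
\end{prop}
\begin{proof}
Since $\A$ is connected, the only obstruction to lifting the homomorphism $\ZZ/2\to\Aut(\A)$ defined
by $\iota$ to an action lies in $H^3(\ZZ/2,\CC^\times)\cong H^4(\ZZ/2,\ZZ)$. This group is generated by
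the square of a class of degree two, whose inflation to $\ZZ/4$ is twice a generator. The obstruction
thus dies on $G=\ZZ/4$, and we obtain an action of $G$ in which a generator $h$ acts as $\iota$.

Put $\C'=\A/G$. By Proposition \ref{prop:finite}, this category is smooth and proper, and
\begin{equation}\label{eq:sectors}
	\HH_i(\C')\cong\bigoplus_{j=0}^3\HH_i(\A,h^j)_G.
\end{equation}
For even $j$, the summand is a quotient of $\HH_i(\A)$. For odd $j$, the element $h^j$ generates $G$,
so $G$ acts trivially on $\HH_i(\A,h^j)$. By \eqref{eq:duality}, the summand is then
\begin{equation}\label{eq:odd}
	\HH_i(\A,\iota)\cong\Ext^i(\iota,S)^*\cong\HH^{i+n}(\A)^*.
\end{equation}

Under \eqref{eq:duality}, the isomorphism $h\simeq S[-n]$ corresponds to a functional $\theta$ on
$\HH_{-n}(\A,h)$. We extend $\theta$ by zero to the other summands of \eqref{eq:sectors}. By
\eqref{eq:duality} for $\C'$, this defines a map of bimodules $\id\to S_{\C'}[-n]$, which induces the
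pairing $(a,b)\mapsto\theta(ba)$ on morphisms. It pairs the summand $H^k\A(x,h^jy)$ of $H^k\C'(x,y)$ only
with the summand $H^{n-k}\A(y,h^{1-j}x)\cong H^{n-k}\A(h^jy,hx)$ of $H^{n-k}\C'(y,x)$. On these summands
it is the Serre duality pairing of $\A$. Hence the pairing is perfect, and $\C'$ is Calabi--Yau of
dimension $n$.

It follows that $\HH^i(\C')\cong\HH_{i-n}(\C')^*$. By \eqref{eq:sectors}, \eqref{eq:odd} and our
assumptions, this space vanishes for $i<0$ and has dimension two for $i=0$. On the other hand,
\[
	\HH^0(\C')\cong\bigoplus_{j=0}^3\HH^0(\A,h^j)^G.
\]
Here the summands with odd $j$ vanish, since $\HH^0(\A,\iota)\cong\HH_{-n}(\A)^*=0$, and those with even
$j$ have dimension at most one. So there is a $G$-invariant isomorphism $u:\id\to h^2$, which we
normalize so that $u^2=1$. The idempotents $(1\pm u)/2$ split $\C'$, up to Morita equivalence, into a
product of two connected smooth and proper Calabi--Yau categories of dimension $n$. Let $\C$ be one of
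them. Multiplication by $u$ exchanges the summands $j$ and $j+2$ of \eqref{eq:sectors}. Each eigenspace
of $u$ is thus isomorphic to the sum of the summands $j=0$ and $j=1$. This is the first formula.

The functor $\iota$ acts on $\HH_*(\A)$ as an involution. By the Lefschetz formula for smooth and proper
dg algebras \cite{lunts}, its supertrace equals
\[
	s=\sum_i(-1)^i\dim\HH_i(\A,\iota)=(-1)^n\sum_i(-1)^i\dim\HH^i(\A).
\]
Therefore $\chi(\C)=\frac12(\chi(\A)+s)+s$.
\end{proof}

\subsection{Unboundedness}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Hochschild homology is additive in semiorthogonal decompositions. By Theorem \ref{thm:enriques}(2), we
have
\[
	\HH_*(\A_g)\cong\HH_*(\D)^{\oplus6(g-1)}.
\]
Hence $\HH_i(\A_g)=0$ for $|i|>3$, and $\chi(\A_g)=432(g-1)$. We may therefore apply Proposition
\ref{prop:cover} with $n=4$. By Theorem \ref{thm:enriques}(3), the resulting category $\C_g$ satisfies
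\[
	\chi(\C_g)=\frac12\cdot432(g-1)+\frac32\cdot144(g-1)=432(g-1).
\]
The space $\HH^1(\C_g)\cong\HH_{-3}(\C_g)^*$ contains $\HH^1(\A_g)\cong\CC^{2g}$ as a summand.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For $n=4$ we use the categories $\C_g$. For $n\ge5$, let $X\subset\mathbb P^{n-3}$ be a smooth
hypersurface of degree $d=n-2$. By the K\"unneth formula, $\C_g\otimes D^b(X)$ is a connected smooth and
proper Calabi--Yau category of dimension $n$, and its Hochschild homology has dimension at least
$432(g-1)$. Its Euler characteristic is $432(g-1)\chi(X)$, where
\[
	\chi(X)=\frac{(1-d)^d-1}{d}+d
\]
is nonzero for $d\ge4$.
\end{proof}

\begin{rem}
The Hochschild complex of a smooth and proper dg category over a commutative ring is perfect and
commutes with base change. The total dimension of Hochschild homology is therefore bounded on the
fibres of any family over a base of finite type. In particular, neither the categories $\C_g$ nor the
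admissible subcategories $\A_g$ fit into finitely many such families.
\end{rem}

\end{document}
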